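\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Rep}{\underline{\mathrm{Rep}}}
\newcommand{\Perm}{\underline{\mathrm{Perm}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\acl}{\operatorname{acl}}

\begin{document}

\title[Deligne categories and positive measures]{Deligne categories and positive measures: symmetric groups and finite general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

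\begin{abstract}
The Deligne categories of $S_n$ and $GL_n(\F_q)$ come from measures on oligomorphic groups, and these measures are positive when the parameter is infinitely large. We study which other groups carry a positive measure.

We show that a homogeneous structure in a finite relational language has a positive measure if and only if it is stable. This proves a conjecture of Anscombe, Macpherson, Steinhorn and Wolf. It also yields the Cherlin--Lachlan bound for finite homogeneous structures without the classification of finite simple groups.

In the second part we allow any oligomorphic group with at most $\exp(n^{O(1)})$ orbits on $n$-tuples. If it has a positive measure depending on one parameter, then either it is built from symmetric groups, or the tensor category of an open subgroup contains an $\F_q$-linear Frobenius space and receives a faithful functor from a Deligne category of $GL_n(\F_q)$.
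\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Representations of a series of finite groups can sometimes be continued to a non-integral rank. Deligne \cite{Del} did this for the symmetric groups, and Knop \cite{K} for the groups $GL_n(\F_q)$. Entova-Aizenbud and Heidersdorf \cite{EAH} identified what Knop's category $\Rep(GL_t(\F_q))$ adds to Deligne's. It is freely generated by an \emph{$\F_q$-linear Frobenius space} of dimension $t$, that is, by a commutative Frobenius algebra with a compatible addition and scalar multiplication.

Harman and Snowden \cite{HS} obtain both families from one construction. It attaches a rigid tensor category $\Perm(G;\mu)$ to an oligomorphic group $G$ with a measure $\mu$. Every semisimple pre-Tannakian category generated by an \'etale algebra arises in this way \cite{HS2}. Which groups have measures is one of the main problems posed in \cite{HS2}, and it has mostly been studied one class of structures at a time; see \cite{CR,Sno} for recent examples.

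The measures of Deligne and Knop have an additional property. The set of injective $n$-tuples has measure $t(t-1)\cdots(t-n+1)$, and the set of linearly independent $n$-tuples has measure $(t-1)(t-q)\cdots(t-q^{n-1})$. Both are positive if $\R(t)$ is ordered so that $t$ is infinitely large. We call a measure with values in an ordered field \emph{positive} if every non-empty set has positive measure. Equivalently, the form $\tr(AA^*)$ on the morphism spaces of $\Perm(G;\mu)$ is positive definite. Any measure obtained as a limit of counting is positive, while the Euler characteristic on $(\mathbb Q,<)$ is not.

We ask how far positivity alone forces a category to resemble those of Deligne and Knop. Our main result answers this for homogeneous structures in a finite relational language.

\begin{introthm}[see Theorem \ref{thm:main}]\label{thm:A}
Let $M$ be a countably infinite homogeneous structure in a finite relational language. Then $\operatorname{Aut}(M)$ has a positive measure if and only if $M$ is stable.
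\end{introthm}

The stable structures in question were classified by Lachlan \cite{Lac,CL}. They are coordinatized by pure sets, so their groups are built from infinite symmetric groups and finite groups.

Anscombe, Macpherson, Steinhorn and Wolf \cite{AMSW} conjectured that such a structure $M$ is a limit of a \emph{multidimensional exact class} of finite structures only if it is stable. They verified this for graphs and several other binary structures. Their conjecture is the case of Theorem \ref{thm:A} in which the measure comes from counting.

Theorem \ref{thm:A} also bounds the length of half-graphs in sufficiently regular finite structures (Corollary \ref{cor:regular}). For graphs, such structures were classified by Cameron \cite{Cam}. For finite homogeneous structures the bound is the theorem of Cherlin and Lachlan \cite{CL}. Their proof uses the classification of finite simple groups, which Lachlan and Shelah \cite{LS} had avoided for binary languages. Our proof does not use it in any arity.

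Vector spaces are not homogeneous in a finite relational language. Our second result says that, within a range of growth, they are the only way to leave the class of groups built from symmetric groups.

\begin{introthm}[see Theorem \ref{thm:second}]\label{thm:B}
Let $M$ be a countably infinite $\omega$-categorical structure, and let $\mu$ be a positive measure for $G=\operatorname{Aut}(M)$ with values in $\R((t^{-1}))$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is $\omega$-stable and all its strongly minimal sets are disintegrated.
\item[(b)] $M$ interprets an infinite vector space $V$ over a finite field $\F_q$. For some open subgroup $U$, the object $\cC(V)$ is an $\F_q$-linear Frobenius space in $\Perm(U;\mu)$, and it defines a faithful symmetric monoidal functor from $\Rep(GL_{\mu(V)}(\F_q))$ to the Karoubi envelope of $\Perm(U;\mu)$.
\item[(c)] For every $s$, the number of $G$-orbits on $M^n$ exceeds $\exp(n^s)$ for large $n$.
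\end{enumerate}
\end{introthm}

In case (a), $M$ is again coordinatized by pure sets \cite{CHL}. The finite classical groups have $\exp(O(n^2))$ orbits and fall under (b). Groups which are smoothly approximated by finite groups are described in \cite{CH} using the classification of finite simple groups; in Theorem \ref{thm:B} no finite approximation is assumed. We do not know whether (c) can be omitted, and we do not classify the groups in case (b).

Let us outline the argument. Suppose that an orbit without small quotients can be cut into two large definable pieces. From such a cut we extract a kernel $\psi(x,y)$ of mean zero, and we study the moments of
$$F(x_1,\dots,x_N)=\E_y\,\psi(x_1,y)\cdots\psi(x_N,y).$$
Their orders of magnitude form a concave sequence of integers, which leaves two possibilities. In the first, the moments have the size of Gaussian moments. Then $F$ is nearly orthogonal to all products of functions of few variables, which is impossible in a finite relational language. In the second, the functions $\psi(\cdot,y)$ multiply like the characters of an abelian group. A Ramsey argument excludes this in a finite relational language, and in Theorem \ref{thm:B} it produces the vector space.

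Several tools are borrowed. Lemma \ref{lem:absolute} is the absolute bound of \cite{DGS}, proved inside a tensor category. Our dimension is Hrushovski's coarse dimension \cite{Hru}, and the box norm is that of Gowers \cite{Gow}. Macpherson \cite{Mac} used Ramsey theory to exclude groups from finitely homogeneous structures, and Step 2 of Proposition \ref{prop:nosplit} adapts his idea. Finiteness of the number of types of indiscernible sequences is exploited in \cite{BFM} in a way similar to our Section \ref{ssec:finite}.

\subsection{Structure of the paper}
In Section \ref{sec:notation} we fix notation and define dimension. In Section \ref{sec:kernels} we prove the absolute bound and draw some finiteness consequences. In Section \ref{sec:corr} we construct the kernel $\psi$ and analyse the two possibilities for its moments. Theorem \ref{thm:A} is proved in Section \ref{sec:arity}, and Theorem \ref{thm:B} in Section \ref{sec:oneparam}.

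\section{Notation}\label{sec:notation}

\subsection{Groups and types}
Throughout, $M$ is a countably infinite $\omega$-categorical structure and $G=\operatorname{Aut}(M)$. An \emph{element} is an element of $M^{eq}$, and it is \emph{real} if it is a finite tuple from $M$. Finite tuples of elements are elements, and we write $BC$ for $(B,C)$. The stabilizers $G_B$ of elements are exactly the open subgroups of $G$. We say that $C$ \emph{extends} $B$ if $G_C\subset G_B$. Every element has a real extension.

A \emph{type over $B$} is a $G_B$-orbit of elements. A \emph{definable set} is a finite union of types over some $B$; these are the finitary $\hat G$-sets of \cite{HS}. The \emph{code} of a definable set is an element with the same stabilizer. A \emph{definable function} is a function invariant under an open subgroup, and it takes finitely many values if its values are scalars.

A \emph{quotient} of a type $P$ over $B$ is a quotient by a $G_B$-invariant equivalence relation. There are finitely many of them, and each fibre is a type over $B$ together with the corresponding point of the quotient. Every type is a quotient of a real type. A type is \emph{strong} if its only finite quotient is a point. The fibres of the finest finite quotient of any type are strong.

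We say that $M$ has \emph{arity $r$} if two real tuples are $G$-conjugate whenever their corresponding subtuples of length at most $r$ are. The same then holds for $G_B$ with $B$ real. A homogeneous structure in a finite relational language has arity $r$ for some $r\geq2$.

\subsection{Positive measures}
A \emph{measure} with values in a field $K$ assigns to each definable set $X$ a value $\mu(X)\in K$. It is additive, invariant under conjugation and definable bijections, equal to $1$ on points, and multiplicative in fibrations of types. Definable functions can then be integrated, and Fubini's theorem holds \cite[\S3]{HS}.

We fix a positive measure $\mu$, and we may assume that $K$ is real closed. We write $\E_{x\in X}$ for the average over $X$. The Cauchy--Schwarz inequality holds for these averages. An infinite set has measure larger than every integer.

For $u,u'\geq0$ in $K$, write $u\ll u'$ if $nu<u'$ for all $n\in\mathbb N$, and write $u\asymp u'$ if each is at most an integer multiple of the other. Put $[a/B]=\mu(G_Ba)$. Then
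$$[ab/B]=[a/bB]\,[b/B],\qquad [a/BC]\leq[a/B].$$
A type over $B$ is a finite union of types over $BC$. Hence it contains an element $a$ with $[a/BC]\asymp[a/B]$; we call such an element \emph{generic over $C$}.

A \emph{Morley tuple} of a type $P$ over $B$ is a tuple $b\in P^n$ with $[b/B]\asymp\mu(P)^n$. Subtuples of Morley tuples are Morley, and so are their images in quotients of $P$. If $S\subset P$ is definable and $\mu(S)\asymp\mu(P)$, then $S$ contains Morley tuples of $P$ of every length.

\subsection{Dimension}
A \emph{scale} is an element $\tau\in K$ larger than every integer. Given a scale, put
$$\deg u=\sup\{\rho\in\mathbb Q:\ |u|\geq\tau^\rho\}\in[-\infty,\infty].$$
Finite degrees add under multiplication. The degree of a finite sum of non-negative terms is the largest of their degrees. The \emph{dimension} of a definable set is $d(X)=\deg\mu(X)$, and we put $d(a/B)=\deg[a/B]$. Note that a set of dimension $0$ may be infinite.

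For elements of finite dimension over $B$ we put
$$I(a;b\,|\,B)=d(a/B)-d(a/bB).$$
This quantity is symmetric and non-negative, and it satisfies the chain rule $I(a;bc\,|\,B)=I(a;b\,|\,B)+I(a;c\,|\,bB)$. If it vanishes we call $a$ and $b$ \emph{independent over $B$} and write $a\perp_Bb$. We use the formal consequences of the chain rule freely.

A type of finite dimension is \emph{connected} if its only quotient of dimension $0$ is a point. Every type of finite dimension has a finest quotient of dimension $0$. The fibres of this quotient are connected and have the dimension of the original type.

\section{Invariant kernels}\label{sec:kernels}

In this section we use the tensor category $\Perm(G_B;\mu)$ to bound the measure of certain quotients. We then show that only finitely many dimensions occur inside a given set when the arity is finite.

\subsection{The absolute bound}
The category $\Perm(G_B;\mu)$ has an object $\cC(X)$ of categorical dimension $\mu(X)$ for each definable $G_B$-set $X$. A morphism $\cC(Z)\to\cC(X)$ is a \emph{kernel}, that is, an invariant function $X\times Z\to K$. Kernels are composed by integration.

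Transposition satisfies $\tr(AA^*)=\int A^2>0$ for $A\neq0$. Hence the endomorphism algebras are semisimple, and so is the Karoubi envelope. Every non-zero object of the envelope is the image of a self-adjoint idempotent, so it has positive categorical dimension. We define the \emph{rank} of a kernel to be the categorical dimension of its image. It is at most the categorical dimension of any object through which the kernel factors.

\begin{lemma}\label{lem:absolute}
Let $X$ be a type over $B$, and let $\psi$ be a kernel on $X\times Z$ of rank $n$. Write $x\sim x'$ if $\psi(x,\cdot)=\psi(x',\cdot)$. Then
$$\mu(X/{\sim})\leq(n+1)^R,$$
where $R$ is the number of $G_B$-orbits on $X^2$.
\end{lemma}

\begin{proof}
Let $L$ be the image of $\psi$ and put $A=\psi\psi^*$. The kernel $A$ has a constant value $\theta_0$ on the diagonal, and
$$2(\theta_0-A(x,x'))=\int(\psi(x,z)-\psi(x',z))^2\,dz.$$
So $A(x,x')=\theta_0$ exactly when $x\sim x'$. The pointwise product of the kernels $A-\theta$, over the other values $\theta$ of $A$, is therefore a non-zero multiple of the indicator function of $\sim$. The image of this indicator function is $\cC(X/{\sim})$.

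Each $A-\theta$ factors through $L\oplus\mathbf 1$, and a pointwise product of kernels factors through their tensor product. There are at most $R$ factors, and the bound follows.
\end{proof}

\begin{corollary}\label{cor:codes}
Let $Z$ be a definable $G_B$-set of finite dimension, and let $S\subset Z$ be definable. There is a real number $c$ such that $d(b/B)\leq c+n\,d(S)$ for all $n$ and all $b\in S^n$.
\end{corollary}

\begin{proof}
Let $e$ be the code of $S$. Apply Lemma \ref{lem:absolute} to the membership relation on $G_Be\times Z$, whose rank is at most $\mu(Z)$. It shows that $c=d(e/B)$ is finite. Now $d(b/B)\leq d(e/B)+d(b/eB)\leq c+n\,d(S)$.
\end{proof}

\begin{corollary}\label{cor:gap}
Let $Y$ be a connected type over $B$. Let $\psi$ be a kernel on $X\times Y$ with $|\psi|\leq1$ and $\E_y\psi(x,y)=0$ for all $x$. Put $\lambda(y,y')=\E_x\psi(x,y)\psi(x,y')$. Then $\deg\E\lambda^2<0$.
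\end{corollary}

\begin{proof}
The kernel $\Lambda=\lambda/\mu(Y)$ is self-adjoint and positive semi-definite, and it kills the constant functions. Write its spectral decomposition as $\Lambda=\sum\theta_iE_i$ with $\theta_i>0$, and let $n_i$ be the rank of $E_i$. Then $\sum\theta_in_i=\tr\Lambda\leq1$.

The symmetric kernel $E_i$ is non-zero and kills the constants, so its rows are not all equal. As $Y$ is connected, Lemma \ref{lem:absolute} gives $\deg n_i>0$. Hence $\deg\theta_i<0$ for every $i$, and $\E\lambda^2=\sum\theta_i^2n_i\leq\max\theta_i$.
\end{proof}

\subsection{Finiteness of dimensions}\label{ssec:finite}

\begin{lemma}\label{lem:ramsey}
Suppose that $M$ has arity $r$, and let $Z$ be a definable $G_B$-set. There are finitely many sequences $(Q_n)_{n\geq r}$ of $G_B$-orbits $Q_n\subset Z^n$ with the following property. For every type $P\subset Z$ over an extension of $B$, one of these sequences has a Morley tuple of $P$ in each $Q_n$.
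\end{lemma}

\begin{proof}
We may assume that $Z$ is a type, and we write it as a quotient of a real type $\tilde Z$. Let $\tilde B$ be a real extension of $B$. Lift a long Morley tuple of $P$ to $\tilde Z$, and colour its increasing subtuples of length $r$ by their types over $\tilde B$. By Ramsey's theorem there are monochromatic subtuples of any prescribed length $n$, and one colour can be used for all $n$. Since $M$ has arity $r$, the colour and $n$ determine the type of such a subtuple over $\tilde B$. There are finitely many colours.
\end{proof}

\begin{corollary}\label{cor:finitedim}
Suppose that $M$ has finite arity and $d(Z)<\infty$. Then the types $P\subset Z$ over extensions of $B$ have only finitely many different dimensions.
\end{corollary}

\begin{proof}
Let $(Q_n)$ be a sequence attached to $P$ by Lemma \ref{lem:ramsey}. By Corollary \ref{cor:codes} we have $n\,d(P)\leq d(Q_n)\leq c+n\,d(P)$. So $d(P)=\lim d(Q_n)/n$.
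\end{proof}

\section{Correlations}\label{sec:corr}

In this section we study a connected type which can be cut into two large pieces. The results needed later are Propositions \ref{prop:free} and \ref{prop:bounded}.

\subsection{Minimal kernels}

\begin{definition}
A connected type $Z$ \emph{splits} if it has a definable subset $S$ with $d(S)=d(Z\setminus S)=d(Z)$.

A \emph{minimal kernel} consists of a real type $X$ and a connected type $Y$ over an element $C$, and a kernel $\psi$ on $X\times Y$ with $|\psi|\leq1$, such that:
\begin{enumerate}
\item[(K1)] $d(Y)=1$, and every type in $Y$ over an extension of $C$ has dimension $0$ or $1$;
\item[(K2)] $\E_y\psi(x,y)=0$;
\item[(K3)] the constant $v=\E_y\psi(x,y)^2=\E_x\psi(x,y)^2$ has degree $0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:minimal}
Suppose that $M$ has finite arity, or that $\mu$ takes values in $\R((t^{-1}))$. If a connected type splits at some scale, then there is a minimal kernel, and we may take $\tau=\mu(Y)$.
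\end{proposition}

\begin{proof}
Let the type $Z$ over $B$ be split by $S$. Choose a real tuple $x_0$ over which $S$ is defined, and put $X_0=G_Bx_0$. We obtain a family $(S_x)_{x\in X_0}$ of conjugates of $S$, with indicator function $\chi(x,z)$. Put
$$\rho(z,z')=\E_{x\in X_0}|\chi(x,z)-\chi(x,z')|.$$
The condition $\deg\rho(z,z')<0$ is an invariant equivalence relation on $Z$. Let $\bar Z$ be the quotient. If $\sigma=\mu(S)/\mu(Z)$, then $\E\rho=2\sigma(1-\sigma)$ has degree $0$. So $\bar Z$ is not a point, and therefore $d(\bar Z)>0$.

Let $\psi_0(x,y)$ be the average of $\chi(x,\cdot)$ over the fibre above $y\in\bar Z$. For $z$ in this fibre, $\E_x|\chi(x,z)-\psi_0(x,y)|$ has negative degree. Hence $\E_x(\psi_0(x,y)-\psi_0(x,y'))^2$ has degree $0$ whenever $y\neq y'$.

Among the types in $\bar Z$ over extensions of $B$, choose one of least positive dimension. It exists by Corollary \ref{cor:finitedim} in the first case, and because the dimensions are discrete in the second. Passing to a fibre, we may assume that it is connected; call it $Y$, and let $C$ be its base. Replacing $\tau$ by $\mu(Y)$ multiplies all degrees by a positive real number, and gives (K1).

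Finally put $\psi(x,y)=\psi_0(x,y)-\E_{y'\in Y}\psi_0(x,y')$. Then (K2) holds, and
$$2\,\E_x\E_y\psi^2=\E_{y,y'}\E_x(\psi_0(x,y)-\psi_0(x,y'))^2$$
has degree $0$. So (K3) holds on some $G_C$-orbit $X\subset X_0$.
\end{proof}

\subsection{Moments}
For the rest of this section we fix a minimal kernel. All types and dimensions are taken over $C$, which we omit from the notation. By (K1), tuples from $Y$ have integral dimension.

For a tuple $A=(y_1,\dots,y_n)$ from $Y$ put
$$u_A(x)=\prod_j\psi(x,y_j),\qquad\lambda(A)=\E_xu_A(x).$$
We call $A$ \emph{correlated} if $\deg\lambda(A)=0$. We also put
$$F_N(x_1,\dots,x_N)=\E_y\prod_{i=1}^N\psi(x_i,y).$$
All these functions are bounded by $1$ in absolute value, and Fubini's theorem gives
\begin{equation}\label{eq:moment}
\E F_N^n=\E_{A\in Y^n}\lambda(A)^N.
\end{equation}
The average of $\lambda(A,A)$ over $A\in Y^m$ is $v^m$, so correlated tuples of length $2m$ exist. Define
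$$\kappa(m)=\min\{2m-d(A):\ A\in Y^{2m}\text{ is correlated}\}.$$

\begin{lemma}\label{lem:kappa}
For fixed $m$ and all large even $N$ we have $\deg\E F_N^{2m}=-\kappa(m)$. Moreover, either $\kappa(m)=m$ for all $m$, or there is $k\geq1$ such that $\kappa(m)=\min(m,k)$ for all $m$.
\end{lemma}

We call these the \emph{free case} and the \emph{bounded case}.

\begin{example}
Let $X=Y$ be the set of non-zero vectors in an infinite symplectic space over $\F_2$. Let $\psi$ be the function $(-1)^{\langle x,y\rangle}$, centred and divided by $2$. A tuple is correlated exactly when its sum is zero, so we are in the bounded case with $k=1$. For the signed adjacency function of a random graph one would expect a tuple to be correlated only when its entries are equal in pairs. This is the behaviour in the free case.
\end{example}

\begin{proof}[Proof of Lemma \ref{lem:kappa}]
For even $N$, the right side of \eqref{eq:moment} is a sum of non-negative terms, one for each type in $Y^{2m}$. The type of $A$ contributes a term of degree $d(A)-2m+N\deg\lambda(A)$. For large $N$ the correlated types dominate, which proves the first claim.

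It follows that $\kappa$ is non-decreasing, since $|F_N|\leq1$. It is concave by the Cauchy--Schwarz inequality. We have $\kappa(0)=0$. The pair $(y,y)$ is correlated by (K3), and no pair of dimension $2$ is correlated by Corollary \ref{cor:gap}. Hence $\kappa(1)=1$. As $\kappa$ takes integer values, the second claim follows.
\end{proof}

\subsection{The free case}
View $X^{sN}$ as a product of $s$ blocks $X^N$. A \emph{cylinder function} is a product $g_1\cdots g_s$ of definable functions with $|g_j|\leq1$, where $g_j$ does not depend on the $j$-th block.

\begin{proposition}\label{prop:free}
In the free case, for every $s\geq2$ there is $N$ such that $F=F_{sN}$ has the following properties.
\begin{enumerate}
\item $\deg\E F^2=-1$ and $\deg\E|F|\geq-\frac12$.
\item There is $\varepsilon\in K$ with $\deg\varepsilon<-\frac12$ such that $|\E Fg|\leq\varepsilon$ for all cylinder functions $g$.
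\end{enumerate}
\end{proposition}

\begin{proof}
Let $N$ be large and even. By Lemma \ref{lem:kappa}, $\E F^2$ and $\E F^4$ have degrees $-1$ and $-2$. Two applications of the Cauchy--Schwarz inequality give $(\E F^2)^3\leq(\E|F|)^2\,\E F^4$, which proves (1).

Applying the Cauchy--Schwarz inequality once in each block, we get $|\E Fg|^{2^s}\leq\Phi$, where
$$\Phi=\E\prod_{\omega\in\{0,1\}^s}F(x_1^{\omega_1},\dots,x_s^{\omega_s})=\E_{(y_\omega)}\prod_{j=1}^s\prod_{e=0}^1\lambda(y_\omega:\omega_j=e)^N.$$
Here the $x_j^e$ range over $X^N$, and $y=(y_\omega)$ ranges over tuples from $Y$ indexed by the cube $\{0,1\}^s$. It suffices to prove that $\deg\Phi<-2^{s-1}$.

For large $N$ we may ignore the types in which some face $\{\omega_j=e\}$ is not correlated. In the remaining types each face has dimension at most $2^{s-2}$, because we are in the free case. So $d(y)\leq2^{s-1}$.

Suppose that equality holds. The function $T\mapsto d(y_T)+d(y_{T^c})-d(y)$ on subsets of the cube is non-negative and submodular, so its zero set is closed under intersection. It vanishes on all faces, and hence on all singletons. Thus the $y_\omega$ are independent and $d(y)=2^s$, a contradiction. Therefore $d(y)\leq2^{s-1}-1$, and the type of $y$ contributes a term of degree at most $d(y)-2^s\leq-2^{s-1}-1$.
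\end{proof}

\subsection{The bounded case}
We now assume that $\kappa(m)=\min(m,k)$. We first record two properties of correlated tuples.

Fix an even $N$ with $\deg\E F_N^{2k}=-k$. For every tuple $A$ and every $n\geq2k$ we have
\begin{equation}\label{eq:partner}
\E_{w\in Y^n}\lambda(A,w)^N=\E\Big[F_N(x)^n\prod_iu_A(x_i)\Big]\leq\E F_N^{2k}.
\end{equation}
In particular:
\begin{equation}\label{eq:codim}
\text{if $w\in Y^n$, $n\geq2k$ and $(A,w)$ is correlated, then $d(w/A)\leq n-k$.}
\end{equation}

\begin{lemma}\label{lem:reflect}
If $(A,D)$ is correlated, then there is a conjugate $A'$ of $A$ over $D$ such that $A'\perp_DA$ and $(A,A')$ is correlated.
\end{lemma}

\begin{proof}
Let $\bar u$ be the average of $u_{A'}$ over the type $P$ of $A$ over $D$. Then $\E\bar uu_D=\lambda(A,D)$, so
$$\lambda(A,D)^2\leq\E\bar u^2=\E_{A',A''\in P}\lambda(A',A'').$$
Hence some type in $P^2$ has full dimension and is correlated. After conjugating over $D$, we may assume that the first entry is $A$.
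\end{proof}

The next proposition produces a family of elements $w_S$ which behave like the sums $\sum_{i\in S}a_i$ of independent elements of an abelian group. It is essential that their lengths are bounded independently of $\ell$.

\begin{proposition}\label{prop:bounded}
There is an integer $J$ with the following property. For every odd $\ell$ there are independent tuples $a_1,\dots,a_\ell$ from $Y$, a tuple $y\in Y^k$, and for each non-empty $S\subset[\ell]$ a tuple $w_S$ from $Y$ of length at most $J$, satisfying the conditions below. Here $a=(a_1,\dots,a_\ell)$, $a_S=(a_i)_{i\in S}$ and $R_S=(a_{S^c},y)$.
\begin{enumerate}
\item $d(y/a)=0$, and $d(y/a_{S^c})=k$ for all non-empty $S$.
\item $w_S$ is independent of $(a,y,(w_T)_{T\neq S})$ over $a_S$, and also over $R_S$.
\item $I(w_S;a_S)\geq k$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} The number $3k\ell+k$ is even and at least $2k$. So there is a correlated tuple of this length and of dimension $3k\ell$. Let $a$ be a maximal independent subtuple, and let $y$ consist of the remaining $k$ entries. Divide $a$ into blocks $a_1,\dots,a_\ell$ of length $3k$.

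Fix $S$, and let $n=3k|S|$ be the length of $a_S$. By \eqref{eq:codim} we have $I(a_S;R_S)\geq k$. On the other hand $I(a_S;R_S)=d(y/a_{S^c})\leq k$. This proves (1), and it shows that $d(a_S/R_S)=n-k$.

{\bf Step 2.} For $w\in Y^j$ put $c(w)=|\lambda(a_S,w)\lambda(R_S,w)|$, and let $\Theta_j=\E_{w\in Y^j}c(w)^{2N}$. Lemma \ref{lem:reflect}, applied to $(a_S,R_S)$, gives $a'\in Y^n$ with $\deg c(a')=0$ and $d(a'/ay)=n-k$. Hence $\deg\Theta_n\geq-k$.

We now shorten $a'$. By Fubini's theorem, $\Theta_j=\E[g\,F_{4N}^j]$ for a function $g$ on $X^{4N}$ which does not depend on $j$. Define $J$ so that $F_{4N}$ takes exactly $J-2k+1$ values; this number does not depend on $\ell$ or $S$. Let $f$ be the monic polynomial with these values as roots. They lie in $[-1,1]$, so the coefficients of $f$ are bounded by integers. Division with remainder by $f$ gives
$$F_{4N}^n=\sum_{j=2k}^Jc_jF_{4N}^j\qquad\text{with }\deg c_j\leq0.$$
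So $\deg\Theta_j\geq-k$ for some $j$ with $2k\leq j\leq J$.

{\bf Step 3.} By Step 2 there is $w\in Y^j$ with
$$d(w/ay)-j+2N\deg c(w)\geq-k.$$
By \eqref{eq:partner}, applied to $A=a_S$, we also have
$$d(w/ay)-j+N\deg c(w)\leq-k.$$
Since $c(w)\leq1$, we conclude that $\deg c(w)=0$ and $d(w/ay)=j-k$. Thus $(a_S,w)$ and $(R_S,w)$ are correlated. By \eqref{eq:codim}, both $d(w/a_S)$ and $d(w/R_S)$ are at most $j-k$. So $w$ is independent of $(a,y)$ over $a_S$ and over $R_S$.

Apply Lemma \ref{lem:reflect} to $(a_S,w)$. We get a tuple $a''$ such that $(a_S,a'')$ is correlated and $d(a''/a_Sw)=d(a_S/w)$. By \eqref{eq:codim} this dimension is at most $n-k$. Hence $I(w;a_S)\geq k$.

Finally, choose the $w_S$ one at a time, each in the type over $(a,y)$ just constructed and generic over the earlier ones.
\end{proof}

\begin{corollary}\label{cor:sums}
Let $a_1,\dots,a_\ell$ be independent, and let $y\in Y^k$ and the elements $w_S$ of finite dimension satisfy conditions (1)--(3) of Proposition \ref{prop:bounded}.
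\begin{enumerate}
\item[(i)] If $S$ is the disjoint union of non-empty sets $S_1,\dots,S_n$, then $I(w_S;w_{S_1}\cdots w_{S_n})\geq k$.
\item[(ii)] If $i\in T$, then $w_T$ is independent of the tuple of all $w_S$ with $i\notin S$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) By (2) and (3) we have $I(w_S;R_S)=I(w_S;a_S)\geq k$, and $w_S$ is independent of $a_{S^c}$. Therefore
$$I(w_S;y\,|\,a_{S^c})\geq k,\qquad d(y/w_Sa_{S^c})=0,$$
and the same holds for each $S_i$.

Put $W=(w_{S_1},\dots,w_{S_n})$. Over $Wa_{S^c}$ the tuples $a_{S_1},\dots,a_{S_n}$ are independent, and $y$ has dimension $0$ over any $n-1$ of them. If $A\perp_DA'$ and $d(y/AD)=d(y/A'D)=0$, then $d(y/D)=0$. Using this repeatedly, we get $d(y/Wa_{S^c})=0$. Since $(w_S,W)$ is independent of $a_{S^c}$, we obtain
$$I(w_S;W)=I(w_S;W\,|\,a_{S^c})\geq I(w_S;y\,|\,a_{S^c})\geq k.$$

(ii) By (1), $y$ is independent of $a_{[\ell]\setminus i}$. So $R_T$ is independent of $a_{T\setminus i}$, and by (2) so is $w_T$. Also $(w_T,a_T)$ is independent of $a_{T^c}$. Hence $w_T$ is independent of $a_{[\ell]\setminus i}$. By (2), the $w_S$ with $i\notin S$ are jointly independent of $w_T$ over $a_{[\ell]\setminus i}$, and the claim follows.
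\end{proof}

\section{Structures of finite arity}\label{sec:arity}

This section contains the proof of Theorem \ref{thm:A}. We show first that no type splits at any scale, and then that this forces stability.

\subsection{Absence of splitting}
We use the following case of the Graham--Rothschild theorem \cite{GR}. An \emph{$r$-family} in $[\ell]$ is a sequence of $r$ pairwise disjoint non-empty subsets, listed in the order of their least elements. Given $r$ and a number of colours, for all large $\ell$ the following holds: every colouring of the $r$-families in $[\ell]$ admits an $(r+1)$-family such that all $r$-families made of unions of its members have the same colour.

\begin{proposition}\label{prop:nosplit}
If $M$ has finite arity, then no connected type splits, at any scale.
\end{proposition}

\begin{proof}
Let $M$ have arity $r\geq2$, and suppose that some connected type splits. By Proposition \ref{prop:minimal} there is a minimal kernel. Let $\tilde C$ be a real extension of its base $C$. We exclude both cases of Lemma \ref{lem:kappa}.

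{\bf Step 1: the free case.} Apply Proposition \ref{prop:free} with $s=r+1$. Any $r$ coordinates of a tuple in $X^{sN}$ miss one of the $s$ blocks. So the indicator function of each $G_{\tilde C}$-orbit on $X^{sN}$ is a cylinder function. There are finitely many orbits, and $F$ is constant on each of them. Hence $\E|F|$ is at most an integer multiple of $\varepsilon$. This contradicts $\deg\varepsilon<-\frac12\leq\deg\E|F|$.

{\bf Step 2: the bounded case.} Write $Y$ as a quotient of a real type. Take the tuples $w_S$ of Proposition \ref{prop:bounded} for a large odd $\ell$, and lift them entrywise to real tuples $\tilde w_S$. Colour an $r$-family $(T_1,\dots,T_r)$ by the lengths of the tuples
$$\tilde w_{T_1},\ \dots,\ \tilde w_{T_r},\ \tilde w_{T_1\cup\dots\cup T_r}$$
together with their joint type over $\tilde C$. The number of colours is bounded independently of $\ell$. Let $(S_1,\dots,S_{r+1})$ be given by the Graham--Rothschild theorem, put $S=S_1\cup\dots\cup S_r$, and compare
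$$(\tilde w_{S_1},\dots,\tilde w_{S_r},\tilde w_S)\qquad\text{and}\qquad(\tilde w_{S_1},\dots,\tilde w_{S_r},\tilde w_{S\cup S_{r+1}}).$$

If we delete the last entry, the two tuples coincide. Suppose that we delete the entry $\tilde w_{S_i}$ instead. Replacing $S_i$ by $S_i\cup S_{r+1}$ in $(S_1,\dots,S_r)$ does not change any least element, so it gives an $r$-family of the same colour. Hence the two shortened tuples are conjugate over $\tilde C$.

Since $M$ has arity $r$, the two full tuples are conjugate over $\tilde C$. But by Corollary \ref{cor:sums}, $w_S$ depends on $(w_{S_1},\dots,w_{S_r})$, whereas $w_{S\cup S_{r+1}}$ does not. This is a contradiction.
\end{proof}

\subsection{Stability}
We begin with a criterion which does not assume finite arity, and which will be used again in Section \ref{sec:oneparam}.

\begin{lemma}\label{lem:criterion}
Suppose that the strong types $P\subset M$ have the following properties.
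\begin{enumerate}
\item For each definable $S\subset P$, either $\mu(S)\ll\mu(P)$ or $\mu(P\setminus S)\ll\mu(P)$.
\item There is no infinite sequence $P_1,P_2,\dots$ of them with $\mu(P_{i+1})\ll\mu(P_i)$ for all $i$.
\end{enumerate}
Then $M$ is $\omega$-stable.
\end{lemma}

\begin{proof}
Let $\mathfrak u$ be an ultrafilter on the definable subsets of $M$. Every member of $\mathfrak u$ contains a strong type which belongs to $\mathfrak u$. By (2) we may choose a strong type $P\in\mathfrak u$ whose measure is minimal for $\ll$. Then $\mu(S\cap P)\asymp\mu(P)$ for all $S\in\mathfrak u$. By (1), $\mathfrak u$ consists exactly of the sets $S$ with $\mu(P\setminus S)\ll\mu(P)$.

So $\mathfrak u$ is determined by $P$, and there are only countably many complete $1$-types over $M$. Every countable model of the theory is isomorphic to $M$, so the theory is $\omega$-stable.
\end{proof}

For the next two lemmas we assume that $M$ has finite arity.

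\begin{lemma}\label{lem:divide}
Let $P$ be a strong type over $B$, and let $S\subset P$ be definable with $\mu(P\setminus S)\asymp\mu(P)$. Then for some $n$ the set $S^n$ contains no Morley tuple of $P$.
\end{lemma}

\begin{proof}
We use induction on the number of quotients of $P$. If $P$ is a point, then $S$ is empty. Otherwise $P$ is infinite, and we take the scale $\tau=\mu(P)$. Let $\pi:P\to P_0$ be the finest quotient of dimension $0$. The type $P_0$ is strong and has fewer quotients than $P$. The fibres of $\pi$ are connected of dimension $1$.

Let $S_0\subset P_0$ be the set of points whose fibre $Z$ satisfies $d(Z\setminus S)<1$. Let $D$ be the symmetric difference of $S$ and $\pi^{-1}(S_0)$. By Proposition \ref{prop:nosplit}, $D$ meets each fibre in a set of dimension less than $1$. These intersections have finitely many different measures, so $d(D)<1$.

It follows that $\mu(P_0\setminus S_0)\asymp\mu(P_0)$. By induction, $S_0$ contains no Morley tuple of $P_0$ of some length $n_0$. By Corollary \ref{cor:codes}, for some $n_1$ every tuple in $D^{n_1}$ has dimension less than $n_1$ over $B$, and so is not Morley. Now $n=n_0+n_1$ has the required property.
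\end{proof}

\begin{lemma}\label{lem:limit}
Let $P$ be a strong type over $B$. For all large $n$, every Morley tuple $(b_1,\dots,b_n,c)$ of $P$ satisfies $[c/b_1\cdots b_n]\asymp\mu(P)$.
\end{lemma}

\begin{proof}
Up to the action of $G_B$, there are finitely many sets $P\cap gP$ with $g\in G$. By Lemma \ref{lem:divide}, the following therefore holds for large $n$: if $gP$ contains a Morley $n$-tuple of $P$, then $\mu(P\setminus gP)\ll\mu(P)$.

Put $b=(b_1,\dots,b_n)$. Choose $g\in G_b$ such that $B'=gB$ is generic over $Bc$ in its type over $b$. Then
$$[c/bB']\asymp[c/b],\qquad[c/bBB']\asymp[c/bB]\asymp\mu(P).$$
The set $gP$ contains the entries of $b$. So $P\setminus gP$ has measure $\ll\mu(P)$. It is defined over $BB'$, so it cannot contain $c$. Thus $c\in gP$, and
$$[c/b]\asymp[c/bB']\leq\mu(gP)=\mu(P).$$
Conversely, $[c/b]\geq[c/bB]\asymp\mu(P)$.
\end{proof}

\subsection{The classification}
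A class of finite structures is a \emph{multidimensional exact class} \cite{AMSW} if it has the following property. For each formula $\varphi(x,y)$ there is a finite partition of the parameter tuples $y$, given by formulas without parameters, such that in each member of the class the number of solutions $x$ is constant on each part.

\begin{theorem}\label{thm:main}
Let $M$ be a countably infinite homogeneous structure in a finite relational language. The following are equivalent.
\begin{enumerate}
\item $\operatorname{Aut}(M)$ has a positive measure.
\item $M$ is stable.
\item $M$ is elementarily equivalent to an ultraproduct of members of a multidimensional exact class.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). We check the hypotheses of Lemma \ref{lem:criterion}. If $\mu(S)\asymp\mu(P)$, then $S$ contains Morley tuples of every length, so $\mu(P\setminus S)\ll\mu(P)$ by Lemma \ref{lem:divide}. This is the first hypothesis.

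Apply Lemma \ref{lem:ramsey} to $Z=M$ over the empty base. If two strong types have the same sequence $(Q_n)$, then their measures are comparable under $\asymp$, by Lemma \ref{lem:limit}. So these measures fall into finitely many classes, which gives the second hypothesis.

(2)$\Rightarrow$(3). This direction is known. By \cite{CHL,Lac}, $M$ is the union of a chain of finite homogeneous substructures, almost all of which satisfy any given sentence true in $M$. Finite homogeneous structures in a fixed finite relational language form a multidimensional exact class.

(3)$\Rightarrow$(1). Embed $M$ elementarily in the ultraproduct. Assign to each definable set its nonstandard cardinality, which lies in an ultrapower of $\R$. By exactness, the cardinality of a set of real tuples depends only on its formula and on the type of its parameters. The same follows for quotients, since all fibres of a quotient of a type have the same cardinality. The other axioms of a measure, and positivity, hold for counting.
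\end{proof}

Call a finite relational structure \emph{$m$-regular} if the number of solutions of a quantifier-free formula in one variable, with fewer than $m$ parameters, depends only on the formula and on the quantifier-free type of the parameters. A finite homogeneous structure is $m$-regular for all $m$.

\begin{corollary}\label{cor:regular}
Let $\varphi(x,y)$ be a quantifier-free formula in a finite relational language. There is $m$ such that no finite $m$-regular structure contains tuples $a_1,\dots,a_m,b_1,\dots,b_m$ for which $\varphi(a_i,b_j)$ holds exactly when $i\leq j$.
\end{corollary}

\begin{proof}
Otherwise take a counterexample for each $m$, and form a non-principal ultraproduct. Regularity implies that it has quantifier elimination, and that the cardinality of a definable set depends only on its formula and the type of its parameters. A countable elementary substructure is then homogeneous and unstable, and counting gives it a positive measure. This contradicts the implication (1)$\Rightarrow$(2) above.
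\end{proof}

\section{Measures depending on one parameter}\label{sec:oneparam}

We now allow any $\omega$-categorical $M$, and assume that $\mu$ takes values in $\R((t^{-1}))$, with $t$ infinitely large. We take for $K$ the field of real Puiseux series. All scales give proportional degrees, and $\deg u=0$ means $|u|\asymp1$. So a set has dimension $0$ exactly when it is finite and non-empty, and connected types are the same as strong types.

\subsection{Results from model theory}
The degree and leading coefficient of $\mu$ make $M$ a measurable structure in the sense of Macpherson and Steinhorn. Such a structure is supersimple, and forking independence agrees with the relation $\perp$ \cite{EM}. We use the following known results.

\begin{enumerate}
\item[(M1)] In a supersimple theory, let $A,A'\subset D$, and suppose that $w\perp_AD$ and $w\perp_{A'}D$. Then $w\perp_eD$ for some element $e\in\acl(A)\cap\acl(A')$, with algebraic closures taken in $M^{eq}$. This follows from the existence of canonical bases in $M^{eq}$ \cite{BPW}.
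\item[(M2)] A \emph{group configuration} consists of six non-algebraic elements, placed at the vertices of a complete quadrilateral. Any two of them, and any three which are not collinear, are independent. Of any three collinear ones, each is algebraic over the other two. An $\omega$-categorical supersimple structure with a group configuration over a finite base interprets an infinite group \cite{BTW,TW}.
\item[(M3)] An $\omega$-categorical supersimple group is finite-by-abelian-by-finite \cite{EW}.
\item[(M4)] In an $\omega$-categorical structure, a strongly minimal set is disintegrated or has the geometry of an affine or projective space over a finite field. This theorem is due to Zilber, Cherlin and Mills; see \cite{CHL}.
\end{enumerate}

\subsection{The trichotomy}

\begin{theorem}\label{thm:second}
At least one of the alternatives (a), (b), (c) of Theorem \ref{thm:B} holds.
\end{theorem}

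\begin{proof}
{\bf Step 1: no type splits.} Then Lemma \ref{lem:criterion} applies, since dimensions are discrete. So $M$ is $\omega$-stable. By (M4), either (a) holds or $M$ interprets an infinite vector space over a finite field.

If some connected type splits, then Proposition \ref{prop:minimal} gives a minimal kernel. We treat its two cases in Steps 2 and 3.

{\bf Step 2: the free case.} We prove (c). Fix $s\geq2$, and take $F$ from Proposition \ref{prop:free}. Let $f=\tau^{1/2}F$ on the types of full dimension in $X^{sN}$, and let $f=0$ elsewhere.

Since $\tau\,\E F^2\asymp1$, the function $f$ is bounded by an integer. By the Cauchy--Schwarz inequality, $\E|\tau^{1/2}F-f|$ is infinitesimal. So $\E|f|\asymp1$, and $\E fg$ is infinitesimal for all cylinder functions $g$, with a uniform bound.

We pass to standard parts, so that probabilities and the values of $f$ become real. Choose $x_j^i\in X^N$ independently and uniformly, for $j\in[s]$ and $i\in[n]$. For $\mathbf i\in[n]^s$ put
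$$\xi_{\mathbf i}=f(x_1^{i_1},\dots,x_s^{i_s}).$$
Each $\xi_{\mathbf i'}$ with $\mathbf i'\neq\mathbf i$ fails to involve one of the arguments of $\xi_{\mathbf i}$. So an event which prescribes all these other values becomes a cylinder function of the arguments of $\xi_{\mathbf i}$, once the remaining variables are fixed. Hence $\xi_{\mathbf i}$ has conditional mean zero given the others, and its expected conditional variance is $\E f^2>0$.

The values of $f$ lie in a fixed finite set. So the conditional entropy of $\xi_{\mathbf i}$ given the others is at least some $c>0$ which does not depend on $n$. The joint entropy is therefore at least $cn^s$. The array $(\xi_{\mathbf i})$ is a function of a type over $C$ in $X^{sNn}$, so there are at least $e^{cn^s}$ such types. Since $X$ is real and $s$ is arbitrary, (c) follows.

{\bf Step 3: the bounded case.} Apply Proposition \ref{prop:bounded} with $\ell=3$. By (M1) there are elements $e_S\in\acl(a_S)\cap\acl(R_S)$ with $w_S\perp_{e_S}(a,y)$. We have
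$$k\leq I(w_S;e_S)\leq d(e_S)\leq I(a_S;R_S)=k.$$
So the $e_S$ have dimension $k$, and they satisfy the hypotheses of Corollary \ref{cor:sums} in place of the $w_S$. By that corollary they are pairwise independent, and $e_{S\cup T}\in\acl(e_S,e_T)$ when $S$ and $T$ are disjoint.

Consider $e_1,e_2,e_3,e_{12},e_{23},e_{123}$, with the four lines
$$\{1,2,12\},\qquad\{2,3,23\},\qquad\{12,3,123\},\qquad\{1,23,123\}.$$
Each line has dimension $2k$, so each of its points is algebraic over the other two. The six points have dimension $3k$, and they are all algebraic over any non-collinear triple. So they form a group configuration.

By (M2) and (M3), $M$ interprets an infinite abelian group. It has finite exponent by $\omega$-categoricity. For some prime $q$, its $q$-torsion is an infinite $\F_q$-vector space.

{\bf Step 4: the functor.} It remains to deduce (b) when $M$ interprets an infinite $\F_q$-vector space $V$. Let $U$ be the stabilizer of the parameters. To match the coefficients of \cite{EAH}, we embed $K$ in $\mathbb C$ as an abstract field.

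For a subspace $R\subset\F_q^{m+n}$, the solutions in $V^{m+n}$ of the linear equations in $R$ form a $U$-invariant set. Its indicator function is a morphism $f_R:\cC(V)^{\otimes m}\to\cC(V)^{\otimes n}$. To compose two such morphisms, one integrates over the solutions of a system of linear equations. These form the empty set or a translate of a copy of $V^h$, which has measure $\mu(V)^h$. So the $f_R$ obey the composition and tensor rules of \cite{EAH}, with parameter $\mu(V)$.

Thus $\cC(V)$ is an $\F_q$-linear Frobenius space, and we obtain the symmetric monoidal functor in (b). It is faithful, because the functions $f_R$ are linearly independent when $V$ is infinite.
\end{proof}

\end{document}
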